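\documentclass[11pt]{amsart}

\usepackage{amssymb,amsmath}
\usepackage[margin=2.6cm]{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{maintheorem}{Theorem}
\renewcommand{\themaintheorem}{\Alph{maintheorem}}
\theoremstyle{definition}
\newtheorem{question}[theorem]{Question}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\Sing}{Sing}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\spt}{spt}

\title[Singularities forced by symmetry]{Minimal hypersurfaces in four-manifolds\\ with singularities forced by symmetry}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We give a variational construction of embedded minimal hypersurfaces with isolated singularities in dimension four. We minimize perimeter among the sets which each element of a group of isometries either preserves or maps to the complement. Under a mild condition on the group, the singular points of a minimizer are isolated and conical, and they are often unavoidable. Every closed oriented Riemannian $4$-manifold with odd Euler characteristic and an orientation preserving isometric involution contains a singular closed embedded minimal hypersurface. In dimensions up to seven, the zero set of a Killing field is the singular set of infinitely many such hypersurfaces. For rotation subgroups of Coxeter groups we determine the singular set and the tangent cones exactly; these are the cones over Lawson's surfaces. This gives singular examples in flat tori and in closed hyperbolic manifolds, and closed embedded minimal hypersurfaces in the round $S^4$ with arbitrarily many singular points and volume less than twice that of the equator. The factor two is sharp.
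\end{abstract}

\maketitle

\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}\label{sec:intro}

In a Riemannian $4$-manifold, area minimizing and min-max hypersurfaces are smooth \cite{Almgren,Pitts}. General minimal hypersurfaces need not be: the cone over a closed minimal surface in $S^3$ is minimal in $\R^4$, and its suspension is minimal in $S^4$. Beyond these, singular examples without boundary are hard to find. The perturbation and gluing methods of Caffarelli, Hardt and Simon \cite{CHS}, Smale \cite{Smale} and Dimler \cite{Dimler} produce submanifolds with boundary. Carlotto, Li and Wang \cite{CLW} proved that, for a generic metric on a closed manifold, there is no singular minimal hypersurface all of whose singularities are modelled on regular cones of multiplicity one.

Recently Tkachev \cite{Tkachev} described an explicit periodic minimal hypersurface in $\R^4$ with infinitely many singular points, each modelled on the Clifford cone. He presented it as a contribution to the unstable case of Smale's question of which isolated singular sets occur, and he asked about periodic examples modelled on other cones. The minimality of his example comes from an identity for the lemniscatic sine. Its singularities, however, have a simpler cause: no smooth hypersurface can have the same symmetries at these points.

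In this paper we turn that observation into an existence theory. It needs no formulas, and it applies to every metric with suitable symmetries.

By an \emph{embedded minimal hypersurface} we mean the support $M$ of a stationary integral varifold of codimension one whose multiplicity is one almost everywhere. We write $\Sing M$ for the set of points near which $M$ is not a smooth embedded hypersurface. In dimension four, a singular point is \emph{conical} if $M$ has a unique tangent cone there, and this cone is the multiplicity one cone over a smooth closed embedded minimal surface in $S^3$, called the \emph{link}.

Let $G$ be a discrete group of isometries of a complete connected Riemannian manifold $N$, and let $\eps:G\to\{\pm1\}$ be a homomorphism. An element $g$ is \emph{odd} if $\eps(g)=-1$, and \emph{even} otherwise. A function $u:N\to\{\pm1\}$ of locally bounded variation is \emph{odd} if
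\begin{equation}\label{odd}
u\circ g=\eps(g)\,u\qquad\text{for all }g\in G.
\end{equation}
It is an \emph{odd minimizer} if the area of its interface cannot be decreased by local changes respecting \eqref{odd}; see Section~\ref{sec:odd}. When $\dim N=4$, we call $(G,\eps)$ \emph{tame} if the following holds: whenever an odd element $g$ fixes a point $p$ and $dg_p$ fixes a $2$-plane pointwise, $dg_p$ is the rotation by $\pi$ about this plane.

Our first result is a regularity theorem.

\begin{maintheorem}\label{thA}
Let $\dim N=4$, let $(G,\eps)$ be tame, and let $M$ be the interface of an odd minimizer.
\begin{enumerate}
\item[(a)] $M$ is a $G$-invariant embedded minimal hypersurface. The set $\Sing M$ is closed and discrete, and each of its points is fixed by an odd element.
\item[(b)] Every singular point is conical, and its link is connected and has positive genus.
\item[(c)] Let $p$ be fixed by an odd element. If no unit vector $\nu\in T_pN$ satisfies $dg_p\,\nu=\eps(g)\nu$ for all $g$ in the stabilizer $G_p$, then $p\in\Sing M$.
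\end{enumerate}
If $N$ is closed, odd minimizers exist.
\end{maintheorem}

No singular cone in $\R^4$ is stable, so the singular points in Theorem~\ref{thA} can always be removed by a variation which decreases area. The point is that such a variation need not respect \eqref{odd}. Our second result shows that the singularities can be forced by topology alone.

\begin{maintheorem}\label{thB}
Let $N$ be a closed connected Riemannian manifold.
\begin{enumerate}
\item[(a)] Suppose that $N$ is an oriented $4$-manifold with an orientation preserving isometric involution $\sigma\ne\mathrm{id}$. Then $N$ contains a $\sigma$-invariant closed embedded minimal hypersurface $M$ with finitely many singular points, all conical, such that $\Sing M\neq\emptyset$ whenever the Euler characteristic of $N$ is odd.
\item[(b)] For this $M$, and for every $2$-dimensional component $F$ of the fixed set of $\sigma$,
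$$
\#(F\cap\Sing M)\ge c\,|e(F)|,
$$
where $e(F)$ is the normal Euler number of $F$ and $c>0$ is a universal constant.
\item[(c)] Suppose that $\dim N\le7$, and let $Z\ne\emptyset$ be the zero set of a nontrivial Killing field. Then there are closed embedded minimal hypersurfaces $M_j$ with $\Sing M_j=Z$ whose densities at the points of $Z$ tend to infinity. If $\dim N=4$ and $Z$ is finite, the singular points are conical.
\end{enumerate}
\end{maintheorem}

For example, (a) applies to every metric on $\C P^2$ which is invariant under complex conjugation. Part (b) applies to the invariant Ricci-flat metrics on a K3 surface which is a double cover of $\C P^2$; here $e(F)=18$. Part (c) applies to every toric K\"ahler surface. By \cite{CLW}, the symmetry assumption in (a) cannot be dropped.

Our third result describes the singularities completely for a large class of groups. Let $X$ be $S^4$, $\R^4$ or $\mathbb H^4$. Let $P\subset X$ be a Coxeter polyhedron with finitely many facets, not necessarily compact, and let $W$ be the group generated by the reflections in its facets. A \emph{colouring} of $P$ makes each facet red or blue, using both colours, so that facets of different colours are perpendicular whenever they meet. A vertex is \emph{mixed of type $(k,m)$} if it lies on two red facets at angle $\pi/k$ and on two blue facets at angle $\pi/m$. The \emph{skeleton} is the union of the $W$-images of all intersections of a red facet with a blue one. Finally, $\xi_{k-1,m-1}\subset S^3$ is Lawson's minimal surface of genus $(k-1)(m-1)$ \cite{Lawson70}; thus $\xi_{1,1}$ is the Clifford torus.

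\begin{maintheorem}\label{thC}
For every coloured Coxeter polyhedron $P\subset X$ there is an embedded minimal hypersurface $M\subset X$ with the following properties.
\begin{enumerate}
\item[(a)] $M$ contains the skeleton and is invariant under the orientation preserving subgroup of $W$. It is connected if the skeleton is connected.
\item[(b)] $\Sing M$ is exactly the $W$-orbit of the set of mixed vertices of $P$.
\item[(c)] A mixed vertex of type $(k,m)$ is a conical singular point with link $\xi_{k-1,m-1}$.
\end{enumerate}
\end{maintheorem}

In $\R^4$ one may take $P=P_1\times P_2$, where $P_1$ and $P_2$ are Euclidean Coxeter polygons, with the facets coming from $P_1$ red and the others blue. This gives closed embedded minimal hypersurfaces in flat $4$-tori whose links are $\xi_{k-1,m-1}$ for any $k,m\in\{2,3,4,6\}$. For two equilateral triangles the singular set is a lattice and every link has genus four. If $P_2$ is a wedge of angle $\pi/m$, we obtain doubly periodic hypersurfaces with links of arbitrary genus. In $\mathbb H^4$, colour two adjacent facets of the right-angled $120$-cell red and the rest blue. Passing to a torsion-free subgroup of finite index, we obtain a closed hyperbolic $4$-manifold containing a closed embedded minimal hypersurface with Clifford cone singularities.

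Our last result concerns the round sphere, where we know of no earlier example with a finite singular set of more than two points.

\begin{maintheorem}\label{thD}
\begin{enumerate}
\item[(a)] For all $k,m\ge2$ there is a connected closed embedded minimal hypersurface $\Xi_{k,m}\subset S^4$ with
$$
\vol\Xi_{k,m}<m\vol S^3
$$
and exactly $2k+2$ singular points, all conical. The link is $\xi_{1,m-1}$ at $2k$ of them and $\xi_{k-1,m-1}$ at the other two.
\item[(b)] For every $\delta>0$ there is $C(\delta)$ such that a closed embedded minimal hypersurface in $S^4$ with finite singular set and volume at most $(2-\delta)\vol S^3$ has at most $C(\delta)$ singular points.
\end{enumerate}
\end{maintheorem}

Taking $m=2$ in (a), we see that $2\vol S^3$ is exactly the volume at which the number of singular points becomes unbounded.

\medskip
\noindent\textit{Background.}
When $\eps$ is trivial, equivariant minimizers are minimizers in the usual sense. This idea goes back to Lawson \cite{Lawson72}; see also Morgan \cite{Morgan}. For a group of order two, an odd minimizer of least total area is a fundamental domain of least perimeter, a problem studied in dimension three by Choe \cite{Choe}. The argument for Theorem~\ref{thB}(b) is an interior version of White's observation that a normal Euler number can force boundary singularities of mod~$2$ minimizers in $\R^4$; see Guaraco and Parise \cite{GP}.

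Theorem~\ref{thC} extends the reflection construction of Schwarz and Lawson \cite{Lawson70}. Its closest predecessor is the work of Choe and Hoppe \cite{ChoeHoppe}, whose higher-dimensional Schwarz $D$ and Scherk hypersurfaces in $\R^4$ span the skeleton of a coloured cube and of a rectangle times a wedge. They do not discuss singular points, but no hypersurface containing the skeleton can be smooth at a mixed vertex. The uniqueness of Lawson's disc, which we reprove in the form we need, is due to Kapouleas and Wiygul \cite{KW}. Theorem~\ref{thD}(b) is an application of the quantitative stratification idea of Cheeger and Naber \cite{CN}, and the same volume threshold appears in \cite{CLW}. What is new in Theorem~\ref{thD} is mainly part (a).

\medskip
\noindent\textit{Organization of the paper.}
Section~\ref{sec:odd} contains the properties of odd minimizers which hold in every dimension. Theorems~\ref{thA}--\ref{thD} are proved in Sections~\ref{sec:A}--\ref{sec:D}. Section~\ref{sec:remarks} returns to Tkachev's example and to the lattice $E_8$, and lists what remains open.

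\medskip
\noindent\textit{Notation.}

\smallskip
\begin{tabular}{@{}p{0.2\textwidth}p{0.72\textwidth}@{}}
$G$, $G_p$, $\eps$ & the group, the stabilizer of $p$, the sign character\\[2pt]
$\mu_u$, $M_u$ & the perimeter measure $\frac12|Du|$ and the interface $\spt\mu_u$\\[2pt]
$L$, $\nu$ & the link of a tangent cone, a unit normal\\[2pt]
$P$, $W$ & a coloured Coxeter polyhedron and its reflection group\\
\end{tabular}

\section{Odd minimizers}\label{sec:odd}

We use the standard theory of sets of finite perimeter and of varifolds \cite{Maggi,SimonGMT}. Two facts are used repeatedly. Minimizing boundaries are smooth in ambient dimension at most seven. By Allard's theorem \cite{Allard}, there is $\delta_0>0$, depending only on the dimension, such that a stationary integral varifold is smooth near every point of its support with density less than $1+\delta_0$.

Let $d=\dim N$. For $u:N\to\{\pm1\}$ of locally bounded variation put $\mu_u=\frac12|Du|$ and $M_u=\spt\mu_u$. A ball $B$ centred at $p$ is \emph{small} if its radius is less than the injectivity radius at $p$ and $gB\cap B=\emptyset$ for $g\notin G_p$. An odd function $u$ is an \emph{odd minimizer} if
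$$
\mu_u(B)\le\mu_v(B)
$$
for every small ball $B$ and every $v:B\to\{\pm1\}$ which is odd under $G_p$ and equals $u$ outside a compact subset of $B$. In normal coordinates at $p$, the group $G_p$ acts linearly.

If $N$ is closed, then $G$ is finite, and $N$ has a smooth equivariant triangulation \cite{Illman}. The group acts freely on its $d$-simplices, so assigning signs orbit by orbit gives an odd function of bounded variation. Condition \eqref{odd} is closed in $L^1$. Hence some odd function minimizes $\mu_u(N)$, and it is an odd minimizer.

\begin{lemma}\label{lem:basic}
Let $u$ be an odd minimizer.
\begin{enumerate}
\item[(i)] $M_u$ is an embedded minimal hypersurface, and $\mu_u$ is its area measure.
\item[(ii)] If $G_p$ has no odd element, then near $p$ the function $u$ minimizes perimeter among all competitors.
\item[(iii)] If $G_p$ has an odd element, then $p\in M_u$.
\item[(iv)] If $p$ is a regular point of $M_u$ with unit normal $\nu$, then $dg_p\,\nu=\eps(g)\nu$ for all $g\in G_p$.
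\end{enumerate}
\end{lemma}

\begin{proof}
(i) The multiplicity one varifold of the reduced boundary of $\{u=1\}$ is $G$-invariant. Its first variation along a vector field supported in a small ball is therefore unchanged when the field is averaged over $G_p$. The flow of the averaged field commutes with $G_p$ and produces odd competitors, so the first variation vanishes. A partition of unity gives stationarity. By the monotonicity formula, $M_u$ differs from the reduced boundary by a null set.

(ii) Let $B'$ be a closed ball concentric with a small ball $B$ and contained in it. Consider the functions of least perimeter in $B$ among all those equal to $u$ outside $B'$. This family is $G_p$-invariant. It is closed under taking maxima, because $\mu_{\max(v,w)}+\mu_{\min(v,w)}\le\mu_v+\mu_w$. The maximum of the $G_p$-translates of one member is thus an invariant member, and $u$ has no greater perimeter than this function.

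(iii) The function $u$ is not constant on any ball centred at $p$.

(iv) Near $p$, the function $u$ takes opposite constant values on the two sides of $M_u$. So $g$ preserves the sides if it is even and exchanges them if it is odd.
\end{proof}

\begin{lemma}\label{lem:compact}
Let $\Gamma\subset O(d)$ be a finite group with a sign character, and let $h_j$ be $\Gamma$-invariant metrics on a ball $B$ centred at $0$ which converge smoothly to a metric $h$. Suppose that $u_j$ is odd and minimizes $h_j$-perimeter under compactly supported odd changes in $B$. Then a subsequence converges in $L^1_{\rm loc}$ to an odd function $u$ with the same property for $h$, and $M_{u_j}\to M_u$ as varifolds.
\end{lemma}

\begin{proof}
Let $w$ be the odd function equal to $\eps(g)$ on $gD$, where $D$ is a polyhedral fundamental cone of $\Gamma$. Replacing $u_j$ by $w$ in a concentric ball gives a uniform local bound for $\mu_{u_j}$, hence a convergent subsequence. The usual proof that the limit is minimizing and that $\mu_{u_j}\to\mu_u$ \cite[\S37]{SimonGMT} glues a competitor for $u$ to $u_j$ along a generic sphere. We take this sphere centred at $0$. The glued function is then odd, and the proof applies without change. By Allard's compactness theorem every varifold limit of $M_{u_j}$ is integral. Its weight is $\mu_u$, so it is the varifold $M_u$.
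\end{proof}

In particular, every sequence of blow-ups of $u$ at $p\in M_u$ subconverges to a \emph{tangent function} $u_0$ on $T_pN$, which is an odd minimizer for $G_p$. By the monotonicity formula $u_0$ is homogeneous of degree zero, and $M_{u_0}$ is a tangent cone of $M_u$ with multiplicity one. If $M_{u_0}$ is a hyperplane, then $p$ is regular. As usual, the tangent functions of $u_0$ at a point $y\ne0$ are invariant under translations along $y$.

\section{Regularity in dimension four: proof of Theorem~\ref{thA}}\label{sec:A}

Tameness is inherited by stabilizers and by their linear actions.

\begin{proposition}\label{pro:cone}
Let $\Gamma\subset O(4)$ be finite and tame, and let $u$ be a nonconstant homogeneous odd minimizer on $\R^4$. Then $M_u\setminus\{0\}$ is smooth.
\end{proposition}

\begin{proof}
\emph{Step 1: if $u$ is invariant along a $2$-plane $\Pi$ which $\Gamma$ fixes pointwise, then $M_u$ is a hyperplane.} If $\Gamma$ has no odd element, this follows from Lemma~\ref{lem:basic}(ii). Otherwise, by tameness, its only odd element is the rotation $\sigma$ by $\pi$ about $\Pi$, and so $\Gamma=\{1,\sigma\}$. The interface is the product of $\Pi$ with finitely many rays in $\Pi^\perp$, and these rays come in opposite pairs.

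Suppose there are more than two rays. Then two consecutive ones bound a sector of angle $\alpha<\pi$. Let $T$ be the isosceles triangle with unit legs on these rays, and let $D_R\subset\Pi$ be a disc of radius $R$. Change the sign of $u$ on $(T\cup-T)\times D_R$. The new function is odd, and its perimeter is smaller than that of $u$ by at least
$$
4\bigl(1-\sin\tfrac\alpha2\bigr)\pi R^2-CR .
$$
This is positive for large $R$, a contradiction.

\emph{Step 2: if $u$ is invariant along a line $\ell$ which $\Gamma$ fixes pointwise, then $M_u$ is a hyperplane.} Let $z\in M_u\cap\ell^\perp$, $z\neq0$. A tangent function at $z$ is invariant along $\ell+\R z$, and $\Gamma_z$ fixes this plane pointwise. By Step 1, $z$ is regular. Hence $M_u$ meets the unit sphere of $\ell^\perp$ in a disjoint union of great circles, that is, in a single great circle.

\emph{Step 3.} A tangent function at $y\in M_u\setminus\{0\}$ satisfies the hypothesis of Step 2 with $\ell=\R y$ and the group $\Gamma_y$. So $y$ is regular.
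\end{proof}

\begin{proof}[Proof of Theorem~\ref{thA}]
Existence was shown in Section~\ref{sec:odd}. By Lemma~\ref{lem:basic}(i) and (ii), $M$ is an embedded minimal hypersurface, smooth at every point not fixed by an odd element. Suppose that singular points $p_j\neq p$ converge to $p$. Blow up at $p$ with the scales $\operatorname{dist}(p,p_j)$. By upper semicontinuity of density, the resulting tangent cone has a point on the unit sphere with density at least $1+\delta_0$. This contradicts Proposition~\ref{pro:cone} and proves (a).

By Proposition~\ref{pro:cone}, every tangent cone is the multiplicity one cone over a smooth closed embedded minimal surface $L\subset S^3$. Simon's theorem \cite{Simon83} states that a tangent cone with these properties is unique. The surface $L$ is connected \cite{Frankel}. If it has genus zero, it is an equator \cite{Almgren}, and the point is regular. This proves (b). Part (c) follows from Lemma~\ref{lem:basic}(iii) and (iv).
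\end{proof}

\section{Topological obstructions: proof of Theorem~\ref{thB}}\label{sec:B}

\subsection{Involutions}
Let $G=\{1,\sigma\}$ with $\sigma$ odd. Since $\sigma$ preserves orientation, $d\sigma$ at a fixed point is $-\mathrm{Id}$ or a rotation by $\pi$ about a plane. So $G$ is tame. Let $u$ be an odd minimizer and $M=M_u$. By Theorem~\ref{thA}, $M$ has finitely many singular points, all conical.

\begin{proof}[Proof of Theorem~\ref{thB}\,\textup{(a)}]
Suppose that $M$ is smooth. Then it divides $N$ into two compact manifolds $N_\pm$ with common boundary $M$, and $\sigma$ exchanges them. A closed $3$-manifold has Euler characteristic zero, so
$$
\chi(N)=\chi(N_+)+\chi(N_-)-\chi(M)=2\chi(N_+)
$$
is even.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thB}\,\textup{(b)}]
By Lemma~\ref{lem:basic}(iii), $F\subset M$. Let $\nu$ be the unit normal of $M\setminus\Sing M$ pointing into $\{u=1\}$. Along $F\setminus\Sing M$ it is a nowhere vanishing section of the normal bundle of $F$. Hence $e(F)$ is the sum of the indices of $\nu$ at the points of $F\cap\Sing M$. (If $F$ is not orientable, the indices and $e(F)$ are defined using the orientation of $N$.) It suffices to bound each index by a universal constant.

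Let $p\in F\cap\Sing M$ have link $L$. By Allard's theorem the blow-ups of $M$ at $p$ converge smoothly away from the origin. So the index at $p$ is, up to sign, the degree of the map
$$
\nu_L:\ T_pF\cap S^3\longrightarrow (T_pF)^\perp\cap S^3
$$
between great circles. This degree is at most $\sup|A_L|$ in absolute value, where $A_L$ is the second fundamental form.

Now consider all homogeneous odd minimizers on $\R^4$ for a fixed rotation by $\pi$. By Lemma~\ref{lem:compact} this family is compact. By Proposition~\ref{pro:cone} and Allard's theorem, the links along a convergent sequence converge smoothly. Therefore $\sup|A_L|$ is bounded on the family.
\end{proof}

\subsection{Killing fields}

\begin{proof}[Proof of Theorem~\ref{thB}\,\textup{(c)}]
The closure of the flow of the Killing field is a torus of isometries with fixed set $Z$. Since $N$ is closed, this action has finitely many isotropy groups. We can therefore choose a circle subgroup with the same fixed set. Let $g_j$ be its element of angle $\theta_j=2\pi/2^j$, let $G_j$ be the cyclic group generated by $g_j$, and put $\eps(g_j)=-1$. Let $u_j$ be an odd minimizer and $M_j=M_{u_j}$.

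Every odd element of $G_j$ generates $G_j$. The finite isotropy groups of the circle action have bounded order. So, for large $j$, no point outside $Z$ is fixed by an odd element. By Lemma~\ref{lem:basic}(ii), $M_j$ is smooth outside $Z$.

At $p\in Z$ the eigenvalues of $dg_j$ have the form $e^{\mathrm{i}w\theta_j}$, where the integer weights $w$ range over a finite set independent of $p$ and $j$. For large $j$ none of them equals $-1$. By Lemma~\ref{lem:basic}(iii) and (iv), $p$ is singular. Thus $\Sing M_j=Z$. If $\dim N=4$ and $Z$ is finite, then $G_j$ is tame and Theorem~\ref{thA} applies.

Finally, let $v$ be a tangent function of $u_j$ at $p\in Z$, and let $B$ be the unit ball of $T_pN$. The linear field generating the circle action on $T_pN$ is bounded on $B$ by a constant $C$ independent of $p$ and $j$. Since $v\circ dg_j=-v$, integration along the orbits gives
$$
2\vol B=\int_B|v\circ dg_j-v|\le C\theta_j\,|Dv|(B)=2C\theta_j\,\mu_v(B).
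$$
Hence the density of $M_j$ at $p$ is at least a constant multiple of $2^j$.
\end{proof}

\section{Coloured polyhedra: proof of Theorem~\ref{thC}}\label{sec:C}

\subsection{The group and its character}
We use the following standard facts \cite[Chapter~6]{Davis}. The \emph{chambers} $wP$, $w\in W$, tile $X$, and $W$ permutes them simply transitively. The stabilizer $W_p$ of $p\in P$ is generated by the reflections in the facets through $p$. The defining relations of $W$ are $s^2=1$, and $(ss')^k=1$ for facets which meet at angle $\pi/k$.

Facets of different colours meet only at right angles. Hence there is a character $\eps_r$ of $W$ which equals $-1$ on the red generators and $1$ on the blue ones. Define $\eps_b$ in the same way with the colours exchanged. A \emph{wall} is the fixed set of a reflection in $W$; it is red or blue according to which of the two characters is $-1$ on that reflection. Put
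$$
G=\ker(\eps_r\eps_b),\qquad \eps=\eps_r|_G=\eps_b|_G .
$$
Then $G$ is the orientation preserving subgroup of $W$. The chambers $gP$, $g\in G$, will be called \emph{black} and the others \emph{white}. Two chambers with a common facet have different shades.

The stabilizer $W_p$ is the product of a red and a blue reflection group, acting on orthogonal subspaces of $T_pX$. An odd element of $G_p$ is a product $w_rw_b$ in which both factors reverse orientation. If it fixes a $2$-plane, both factors are reflections, and it is a rotation by $\pi$. Thus $(G,\eps)$ is tame. Every point of the skeleton is fixed by an odd element.

\subsection{A minimizer in the black chambers}

\begin{lemma}\label{lem:fold}
There is an odd minimizer $u$ which is constant in each white chamber. If $P$ is compact, it has the least perimeter in $X/G$ among all odd functions.
\end{lemma}

\begin{proof}
Fix the reflection $s$ in a red facet of $P$. An odd function $u$ is determined by the two functions $u_1=u|_P$ and $u_2=(u\circ s)|_P$, which may be prescribed freely. If $s'$ is the reflection in any facet of $P$, then $(u\circ s')|_P=\eps(s's)u_2$. Here $\eps(s's)$ is $1$ if $s'$ is red and $-1$ if $s'$ is blue. The total variation of $u$ in the quotient $X/G$ is therefore
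$$
J(u_1,u_2)=\int_{\mathring P}|Du_1|+\int_{\mathring P}|Du_2|
+\int_{\rm red}|u_1-u_2|+\int_{\rm blue}|u_1+u_2| ,
$$
where the last two integrals are over the facets of $P$ of the given colour. Put $v=u_1u_2$. As all values are $\pm1$, we have $|Dv|\le|Du_1|+|Du_2|$ and $|v\mp1|=|u_1\mp u_2|$. Hence
\begin{equation}\label{fold}
J(u_1u_2,1)\le J(u_1,u_2),
\end{equation}
and the same inequality holds over every Borel subset of $P$.

If $P$ is compact, take an odd function minimizing $J$ and replace it by $(u_1u_2,1)$. In general, let $B_R$ be a large closed ball. Minimize the part of $J$ over $P\cap B_R$ among odd functions with $u_1=u_2=1$ outside $B_R$. By \eqref{fold} there is a minimizer with $u_2\equiv1$. By Lemma~\ref{lem:compact}, applied in small balls, these minimizers subconverge as $R\to\infty$ to an odd minimizer with $u_2\equiv1$.
\end{proof}

Let $M=M_u$. It satisfies Theorem~\ref{thA}, contains the skeleton, and misses the open white chambers. If the skeleton is connected, we replace $M$ at the end by the component which contains it. This proves Theorem~\ref{thC}(a). Every point of $M$ is $G$-equivalent to a point of $P$.

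\subsection{The singular set}
A mixed vertex is singular by Theorem~\ref{thA}(c). Indeed, its stabilizer contains even rotations of two orthogonal planes, and these have no common fixed vector.

Conversely, let $p\in P$ be singular, with link $L\subset S^3\subset T_pX$. Then $L$ is connected, real analytic, $G_p$-invariant, and not an equator. From now on, walls and chambers are those of $W_p$ in $S^3$. Both colours occur, because $G_p$ has an odd element. The surface $L$ misses the open white chambers.

\begin{lemma}\label{lem:walls}
A point of a wall lies in $L$ if and only if it lies on walls of both colours.
\end{lemma}

\begin{proof}
A point on walls of both colours is fixed by an odd element, so it lies in $L$. Suppose that $q\in L$ lies on walls of one colour only.

If there is just one such wall, then near $q$ the surface $L$ lies on its black side. By the maximum principle and analyticity, $L$ equals this wall, which is an equator. This is excluded.

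If there are at least two, their normals span a subspace $\Pi\subset T_qS^3$. The product of any two of the corresponding reflections is even, so it fixes the normal $\nu_L(q)$ by Lemma~\ref{lem:basic}(iv). It follows that $\nu_L(q)\perp\Pi$, that is, $\Pi\subset T_qL$. But $\Pi$ contains directions pointing into the interior of every chamber at $q$. So $L$ enters a white chamber, a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thC}\,\textup{(b)}]
At most four facets pass through $p$. So if $p$ is not a mixed vertex, one colour, say blue, is carried by a single wall $\{t=0\}$, where $t$ is a linear function. By Ros's two-piece theorem \cite{Ros}, every equator cuts a closed embedded minimal surface in $S^3$, other than an equator, into exactly two components. Hence $L_+=L\cap\{t>0\}$ is nonempty and connected. By Lemma~\ref{lem:walls} it meets no wall, so it lies in a single open chamber.

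If there are two red walls, the product of their reflections preserves $L_+$ and moves this chamber, which is impossible. So there is a single red wall $\{s=0\}$. The linear functions $s$ and $t$ have no zeros in $L_+$, and by Lemma~\ref{lem:walls} both vanish on $\partial L_+$. Both solve $\Delta_Lf+2f=0$. They are therefore first Dirichlet eigenfunctions of the connected domain $L_+$, and so they are proportional. Then $L$ is an equator, a contradiction.

Finally, the $G$-orbit of a vertex equals its $W$-orbit, since its stabilizer contains a reflection.
\end{proof}

\subsection{The tangent cones}

\begin{proof}[Proof of Theorem~\ref{thC}\,\textup{(c)}]
Let $p$ be mixed of type $(k,m)$. In suitable coordinates, the black chamber corresponding to $P$ is the tetrahedron
$$
T=\bigl\{(s,a,t,b)\in S^3:\ |a|\le s\tan\tfrac{\pi}{2k},\ \ |b|\le t\tan\tfrac{\pi}{2m}\bigr\}.
$$
The first inequality gives the red faces and the second the blue ones. The edges where the colours meet form a geodesic quadrilateral $Q$. Lawson's surface $\xi_{k-1,m-1}$ is the analytic continuation of an embedded minimal disc $D'\subset T$ with boundary $Q$ and interior in $\mathring T$ \cite{Lawson70}. Let $D$ be the closure of $L\cap\mathring T$. It is nonempty, and $D\cap\partial T\subset Q$ by Lemma~\ref{lem:walls}.

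Write $(s,t)=(\rho\cos\phi,\rho\sin\phi)$. On $T$ we have $\rho>0$ and $0\le\phi\le\pi/2$. Let $R_\tau$ be the rotation which adds $\tau$ to $\phi$ and fixes $\rho,a,b$. Along an orbit, the red inequality is an upper bound for $\phi$ and the blue inequality is a lower bound. Thus an orbit through a point of $Q$ meets $T$ only in that point. An orbit through a point of $\mathring T$ meets $T$ in an arc which joins the blue part of $\partial T\setminus Q$ to the red part. Such an arc must meet $D'$, because $D'$ spans $Q$.

We claim that if $z\in D$ and $z'\in D'$ lie on the same orbit, then $z=z'$. Suppose that $\phi(z')>\phi(z)$ for some such pair. Let $\tau_0>0$ be the largest value of $\phi(z')-\phi(z)$ over all such pairs. A pair attaining $\tau_0$ has neither point in $Q$. So the compact set $K=R_{\tau_0}D\cap D'$ consists of interior points of both surfaces.

Two minimal surfaces which meet at a point without coinciding near it must cross there, by the strong maximum principle, and a crossing persists under small perturbations. By the choice of $\tau_0$, the surfaces $R_\tau D$ and $D'$ are disjoint for $\tau$ slightly larger than $\tau_0$. Hence $R_{\tau_0}D$ and $D'$ coincide near every point of $K$. Then $K$ is a closed minimal surface in the open hemisphere $\{s>0\}$, which is impossible. The case $\phi(z')<\phi(z)$ is excluded in the same way, with $D$ and $D'$ exchanged. This proves the claim.

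The orbit of each $z\in L\cap\mathring T$ meets $D'$, so $z\in D'$. Thus $L$ and $\xi_{k-1,m-1}$ have an open set in common. Both are connected, closed and real analytic, so they are equal.
\end{proof}

\section{The four-sphere: proof of Theorem~\ref{thD}}\label{sec:D}

\subsection{The examples}

\begin{proof}[Proof of Theorem~\ref{thD}\,\textup{(a)}]
Write $\R^5=\C\times\R\times\C$ and consider the Coxeter simplex
$$
P=\bigl\{(z,x,w)\in S^4:\ 0\le\arg z\le\tfrac\pi k,\ \ x\ge0,\ \ 0\le\arg w\le\tfrac\pi m\bigr\}.
$$
Colour the two facets defined by $\arg w$ blue and the other three red. The vertices $(1,0,0)$ and $(e^{\pi\mathrm i/k},0,0)$ are mixed of type $(2,m)$, and each has an orbit of $k$ points. The vertex $(0,1,0)$ is mixed of type $(k,m)$, and its orbit has two points. The other two vertices lie on three red facets and are not mixed. The skeleton is a union of great $2$-spheres. Any two of these meet in $S^4$, so the skeleton is connected. Let $\Xi_{k,m}$ be the hypersurface given by Theorem~\ref{thC}.

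It remains to bound the volume. The function equal to $\eps_b(g)$ on the chamber $gP$, $g\in W$, is odd. Its interface is the union of the $m$ blue walls, which has volume $m\vol S^3$. This interface has non-isolated singularities, so by Theorem~\ref{thA} the function is not an odd minimizer. Lemma~\ref{lem:fold} now gives $\vol\Xi_{k,m}<m\vol S^3$.
\end{proof}

\subsection{The bound below twice the equator}
Fix $\delta>0$, and let $M\subset S^4$ be as in Theorem~\ref{thD}(b). The cone $CM\subset\R^5$ over $M$ is stationary. It is a cycle modulo $2$, because its singular set has dimension at most one. Let $\theta(x,r)$ be the volume of $CM\cap B_r(x)$ divided by that of a $4$-ball of radius $r$. By the monotonicity formula, for $x\in CM$ the function $\theta(x,\cdot)$ is nondecreasing and
\begin{equation}\label{ratio}
1\le\theta(x,r)\le\frac{\vol M}{\vol S^3}\le2-\delta .
\end{equation}

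\begin{lemma}\label{lem:drop}
There are $\eta,r_0>0$, depending only on $\delta$, such that if $x,y\in\Sing M$ and $0<r=|x-y|\le r_0$, then $\theta(x,2r)-\theta(x,r/2)\ge\eta$.
\end{lemma}

\begin{proof}
Otherwise there are $M_j$, $x_j$, $y_j$ for which $r_j$ and the differences both tend to zero. After rotations we may assume that $x_j=x$. A subsequence of $(CM_j-x)/r_j$ converges to a stationary integral varifold $V$, which is invariant under translations along $x$. By \eqref{ratio} its density ratios are at most $2-\delta$. It is a cycle modulo $2$, since this property is preserved under limits of stationary integral varifolds \cite{White}. The points $(y_j-x)/r_j$ subconverge to a unit vector $y\perp x$ at which $V$ has density at least $1+\delta_0$.

By the monotonicity formula, $V$ is conical in the annulus $\frac12<|\cdot|<2$. Hence a tangent cone of $V$ at $y$ has the form $\R^2\times C$, where $C\subset\R^3$ is a stationary integral $2$-dimensional cone. This cone is a cycle modulo $2$, and all its densities are less than $2$. Its link is a finite geodesic network with integer multiplicities \cite{AA}. At each point of the network, the number of emanating arcs, counted with multiplicity, is even and less than four. So the network is a single great circle with multiplicity one. Then $V$ has density one at $y$, a contradiction.
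\end{proof}

\begin{proof}[Proof of Theorem~\ref{thD}\,\textup{(b)}]
For $x\in\Sing M$, call an integer $l\ge0$ \emph{occupied} if some $y\in\Sing M$ satisfies $4^{-l-1}r_0<|x-y|\le4^{-l}r_0$. In that case $\theta(x,\cdot)$ increases by at least $\eta$ on the interval $(\frac12 4^{-l-1}r_0,\,2\cdot4^{-l}r_0)$. No radius lies in more than two of these intervals. By \eqref{ratio}, at most $2/\eta$ integers are occupied.

Choose $S_0\subset\Sing M$ of diameter at most $r_0$ which contains at least a fraction $c(r_0)>0$ of the singular points. Suppose that $S_i$ has at least two points, and let $d_i$ be its diameter. Choose $S_{i+1}\subset S_i$ of diameter at most $d_i/8$ with $\#S_{i+1}\ge\#S_i/C_0$, where $C_0$ is a covering constant of $\R^5$.

If $S_I$ has at least two points and $x\in S_I$, then for each $i\le I$ there is a singular point whose distance from $x$ lies in $[d_i/2,d_i]$. Consecutive distances differ by a factor of at least four, so they give $I+1$ different occupied integers. Hence the process stops after at most $2/\eta$ steps, and $\#\Sing M\le C_0^{2/\eta}/c(r_0)$.
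\end{proof}

\section{Remarks and open questions}\label{sec:remarks}

\subsection{Tkachev's hypersurface}
Let $P=[0,1]^4$, with the facets $x_1,x_3\in\{0,1\}$ red and the others blue. The skeleton of $P$ is the skeleton of the hypersurface in \cite{Tkachev}, and the sign of its defining function is odd for the corresponding group $G$. That hypersurface is singular at the centres of the black cubes, which have trivial stabilizer. So it is not an odd minimizer for $G$. Theorem~\ref{thC} gives a different hypersurface through the same skeleton. It has smaller volume per period cell, and its singular set is exactly $\Z^4$, with Clifford cones at all these points.

\subsection{The lattice $E_8$}
Tkachev asks for periodic examples in $\R^8$ related to $E_8$, with Simons cones or cubic cones as singularities. The method gives a partial answer.

\begin{proposition}
Let $\Lambda\subset\C^m$, $2\le m\le4$, be a lattice with $\mathrm i\Lambda=\Lambda$, for instance $E_8\subset\C^4$. Then $\C^m/\Lambda$ contains a closed embedded minimal hypersurface whose singular set is finite and contains the $2^m$ fixed points of multiplication by $\mathrm i$. For $m\le3$ there are no other singular points.
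\end{proposition}

\begin{proof}
Take an odd minimizer for the group generated by $\mathrm i$, with $\eps(\mathrm i)=-1$. The odd elements $\pm\mathrm i$ have $2^m$ fixed points and no real eigenvector. By Lemma~\ref{lem:basic}, these points are singular, and elsewhere the hypersurface is locally area minimizing. This settles the case $m\le3$.

Let $m=4$. Every tangent cone is area minimizing near each of its points $y\ne0$. Its tangent cones at $y$ split off a line, so they are hyperplanes. As in the proof of Theorem~\ref{thA}(a), singular points cannot accumulate.
\end{proof}

We have not identified the tangent cones of these hypersurfaces.

\subsection{Open questions}
Except in Theorem~\ref{thC}, our results do not determine the links, and they realize only cones with suitable symmetries.

\begin{question}
Let $\sigma$ be a rotation by $\pi$ about a plane in $\R^4$. Is every singular homogeneous odd minimizer for $\{1,\sigma\}$ a Clifford cone? If so, all indices in the proof of Theorem~\ref{thB}(b) are $\pm1$, and $e(F)$ is a signed count of the singular points on $F$.
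\end{question}

\begin{question}
Is Tkachev's hypersurface the odd minimizer for its full isometry group, with the character given by the action on its two sides?
\end{question}

\begin{question}
Which finite collections of regular minimal cones occur as the singularities of a connected properly embedded minimal hypersurface in $\R^4$?
\end{question}

\end{document}
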